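\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\swapnumbers
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\QQ}{\mathscr Q_Q}
\newcommand{\cG}{\mathscr G}
\newcommand{\cH}{\mathscr H}
\newcommand{\cA}{\mathscr A}
\newcommand{\M}{\mathbf M}
\newcommand{\ba}{\mathbf a}
\newcommand{\bh}{\mathbf h}
\newcommand{\be}{\mathbf e}
\newcommand{\bp}{\mathbf p}
\newcommand{\bet}{\boldsymbol\eta}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\tr}{tr}
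\DeclareMathOperator{\Div}{div}

\begin{document}
\title[Singular sets in Hilbert space]{Mass minimizing currents in a separable Hilbert space have rectifiable singular sets of codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T$ be an $m$ dimensional integral current in $\ell_2$, $m\ge2$. If $T$ minimizes mass then its interior singular set is countably $(m-2)$ rectifiable. That set is moreover a countable union of compact sets of finite $(m-2)$ dimensional upper Minkowski content.
\end{abstract}
\maketitle

\section{Introduction}

Throughout, $\ell_2$ is the real separable Hilbert space, and integral currents are those of L. Ambrosio and B. Kirchheim \cite{AK}. An $m$ dimensional integral current $T$ has a weight $\|T\|$, which is an integer valued density times $\cH^m$ on a rectifiable set, and an orienting field $\xi$ of unit simple $m$-vectors. It is \emph{mass minimizing} if
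\[
\M(T)\le\M(T+Z)\qquad\text{for every integral cycle }Z.
\]
A point of $\spt T\setminus\spt\partial T$ is \emph{regular} if, near it, $T$ is an integer multiple of a smooth embedded oriented submanifold. The other points of that set form $\Sing T$. A set is $d$ \emph{rectifiable} if countably many Lipschitz images of $\R^d$ cover $\cH^d$ almost all of it.

Plateau's problem in $\ell_2$ is solved in \cite{AK,We}. L. Ambrosio, C. De Lellis and T. Schmidt \cite{ADS} showed that the regular points of a minimizer are dense. Near a plane of multiplicity $Q$, the linearized problem concerns maps into the space $\QQ(\ell_2)$ of unordered $Q$-tuples that minimize the Dirichlet energy. Their existence is due to P. Bouafia, T. De Pauw and J. Goblet \cite{BDG}, and their H\"older continuity to P. Bouafia, T. De Pauw and C. Wang \cite{BDW}. Starting from that linear theory we prove the following.

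\begin{Theorem}\label{main}
Let $m\ge2$ and let $T$ be a mass minimizing $m$ dimensional integral current in $\ell_2$. Then $\Sing T$ is the union of countably many compact sets $K$ such that
\begin{enumerate}
\item $K$ is $(m-2)$ rectifiable;
\item for every $0<\rho<1$, $K$ can be covered by at most $C_K\rho^{2-m}$ balls of radius $\rho$.
\end{enumerate}
In particular the Hausdorff and packing dimensions of $\Sing T$ do not exceed $m-2$, and $\Sing T$ is countable when $m=2$.
\end{Theorem}

The theorem applies to locally minimizing currents, by restriction to small balls, and to currents in $\R^N\subset\ell_2$. Complex varieties show that $m-2$ is optimal.

In $\R^N$ the bound on the Hausdorff dimension is the theorem of F.J. Almgren \cite{Al}, proved again by C. De Lellis and E. Spadaro \cite{DS3}. Rectifiability in $\R^N$ is due to B. Krummel and N. Wickramasekera \cite{KW} and to C. De Lellis, P. Minter and A. Skorobogatova \cite{DSk,DMS}, after the work of A. Naber and D. Valtorta \cite{NV}; see \cite{DMSV} for the linear case. The constants in those proofs depend on $N$, whereas a minimizer in $\ell_2$ need not lie, even locally, in a finite dimensional subspace. Conclusion (2) appears to be new in $\R^N$ as well. The flat singular points with slower than power decay were known there to be $\cH^{m-2}$ null, but I know of no covering estimate for them; compare \cite{CS}. Unlike \cite{KW,DMS}, we do not prove that tangent cones are almost everywhere unique. Nor do we claim that $\Sing T$ has locally finite measure.

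As in \cite{KW,DSk} we separate the \emph{fast} points, where $T$ approaches a plane at a power rate, from the \emph{slow} points. The main new ingredient is a monotonicity formula at slow points, Theorem \ref{slow}. Let $W$ be the excess of the mass ratio over the density, and let $H$ be the scaled square distance to the best plane. The quotient $W/H$ is a relative of the planar frequency of \cite{KW}. It is monotone up to errors involving a power of $H$, and such powers need not be summable over scales. After a truncation, however, the errors are dominated by the derivative of a power of $W$. This replaces the analysis near unions of planes in \cite{KW,DMS}.

At fast points we measure heights from exact minimal graphs, an idea of C. Brena, C. De Lellis and F. Franceschini \cite{BDF}. Section \ref{s:order} glues such graphs, stopping at a high power of the scale. This variant of Almgren's center manifold, with polynomial weights in the frequency, is also used in \cite{OA} for stationary varifolds in $\R^N$. Both cases rest on a dimension free form of Almgren's approximation theorem, Proposition \ref{approx}. We derive it from the methods of Gehring and Widman, without embedding $\QQ(\ell_2)$ in a linear space.

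\section{Preliminaries}

We assume $m\ge3$ until the last paragraph of the paper. Write $\ell_2=\R^m\times Y$, $\zeta=(x,y)$ and $p(\zeta)=x$. Open balls of $\ell_2$ and of $\R^m$ are denoted $B_r(z)$ and $D_r(x)$, and ``over $A$'' means ``in $A\times Y$''. Integrals on subsets of $\ell_2$ are taken against $\|T\|$ unless another measure is shown. We write $P_T$ for the projection on the tangent plane of $T$, and $v^\perp=v-P_Tv$.

We use the slicing and closure theorems of \cite{AK}, and the isoperimetric inequality \cite{AK,We}: an integral $(m-1)$-cycle $Z$ bounds an integral current of mass at most $C(m)\M(Z)^{m/(m-1)}$. By projection, the filling can be kept in any closed convex set containing $\spt Z$. Stokes' theorem for $C^1$ forms follows by finite dimensional approximation.

From now on $T$ is mass minimizing. So is each of its restrictions that is an integral current. Away from $\spt\partial T$ we have $\int\Div_TX=0$ for $C^1$ fields $X$. The usual consequences hold with constants depending only on $m$ (\cite[\S17]{Si}, \cite{ADS}). These are the monotonicity formula, the existence of the density $\Theta(z)\ge1$ on $\spt T$, and the mean value inequality
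\begin{equation}\label{mean}
g(z)\le Cr^{-m}\int_{B_r(z)}g\qquad\text{if }z\in\spt T,\ g\ge0,\ \tr(P_TD^2g)\ge-C'r^{-2}g,
\end{equation}
where $C$ also depends on $C'$. Theorem \ref{main} is local. We therefore work in a region which misses $\spt\partial T$ and in which $\|T\|(B_r(z))\le\Lambda r^m$ for all balls. There $\spt T$ is a doubling set. Constants depend on $m$ and $\Lambda$ unless stated otherwise.

\begin{Lemma}\label{rot}
\begin{enumerate}
\item Given subspaces $E_{j,l}\subset\ell_2$ with $\dim E_{j,l}\le N_l$, there are unitary operators $O_j$ that map $E_{j,l}$ into the span of the first $N_1+\dots+N_l$ basis vectors whenever $l\le j$.
\item Let $\mu$ be a finite measure with bounded support such that $\langle z,v\rangle^2\le C\int\langle\cdot,v\rangle^2d\mu$ for all $z\in\spt\mu$ and $v\in\ell_2$. Then $\spt\mu$ spans a finite dimensional space.
\end{enumerate}
\end{Lemma}

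\begin{proof}
(1) is the Gram--Schmidt process. (2) is a classical argument of Grothendieck. If $\langle\cdot,v_1\rangle,\dots,\langle\cdot,v_n\rangle$ are orthonormal in $L^2(\mu)$, the choice $v=\sum\langle z,v_i\rangle v_i$ gives $\sum\langle z,v_i\rangle^2\le C$. Hence $n\le C\mu(\ell_2)$.
\end{proof}

Let $\cA(q)=\sqrt{\det(I+q^*q)}$. A smooth $u:D_r\to Y$ is \emph{minimal} if $\Div D\cA(Du)=0$. Equivalently $g^{ab}(Du)\partial_{ab}u=0$, where $g=I+Du^*Du$.

\begin{Lemma}\label{pde}
There is $\eta_0(m)>0$ with the following properties.
\begin{enumerate}
\item If $u,u'$ are minimal on $D_1$ with slopes at most $\eta_0$, then $\|u-u'\|_{C^l(D_r)}\le C_{l,r}\|u-u'\|_{L^1(D_1)}$ for $r<1$.
\item If $\|U\|_{C^3(D_1)}\le\eta_0$, there is a minimal $u$ with $u=U$ on $\partial D_1$ and $\|u\|_{C^2}\le C\|U\|_{C^3}$.
\item If $z\in\spt T$ and $u$ is minimal on $D_r(pz)$, with $|Du|\le\eta_0$ and $r|D^2u|\le1$, then $g=|y-u(x)|^2$ satisfies $g(z)\le Cr^{-m}\int_{B_r(z)}g$.
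\end{enumerate}
\end{Lemma}

\begin{proof}
The principal part of the system is scalar, and a H\"older norm of $u$ is the supremum of those of $\langle u,v\rangle$, $|v|=1$. So the Cordes--Nirenberg and Schauder estimates hold with their scalar constants. Apply them to $u$, to $u'$ and to the linear equation for $u-u'$, and interpolate, to get (1). Statement (2) is the contraction principle in $C^{2,1/2}$.

For (3) put $w=y-u(x)$. The trace of $D^2u$ along the tangent plane of the graph vanishes, and that plane differs from the tangent plane of $T$ by at most $C|\nabla^Tw|$. Hence
\[
\tr(P_TD^2g)\ge2|\nabla^Tw|^2-Cr^{-1}|w||\nabla^Tw|\ge-Cr^{-2}g,
\]
and \eqref{mean} applies.
\end{proof}

Fix $\eta>0$ much smaller than $\eta_0$. For $z\in\spt T$ define
\[
\bh(z,r)=\inf_M\ \sup_{\spt T\cap B_r(z)}\dist(\cdot,M).
\]
Here $M$ ranges over the smooth minimal $m$ dimensional submanifolds that have no boundary in $B_r(z)$ and lie in the graph of an $\eta$-Lipschitz map over some $m$-plane. Note that $\bh$ is monotone under inclusion of balls. Let $\ba(z,r)\ge\bh(z,r)$ be the same infimum taken over the $m$-planes through $z$. We say that $T$ is \emph{$\eps$-flat in $B_r(z)$ along $\pi$} if $\spt T\cap B_r(z)$ is within $\eps r$ of $z+\pi$. The point $z$ is \emph{fast} if $\ba(z,r)=O(r^{1+\sigma})$ for some $\sigma>0$, and \emph{slow} otherwise.

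\begin{Lemma}\label{flat}
Let $T$ be $\eps$-flat in $B_1(0)$ along $\R^m$, with $\eps$ small. Over $D_{7/8}$ the current $T\res B_1$ projects with a constant multiplicity $\pm Q$, where $1\le Q\le C$. If $\bh(0,1)<h\le2\eps$, there is a minimal $u$ on $D_{1/2}$ with $\|u\|_{C^6}\le C\eps$ and $|y-u(x)|\le2h$ on $\spt T\cap B_1$ over $D_{1/2}$.
\end{Lemma}

\begin{proof}
The multiplicity is constant by the constancy theorem. Suppose it is $0$, and choose $r\in(1/2,3/4)$ such that the slice by $|x|=r$ has mass at most $C$. The affine homotopy from this slice to its projection, which is zero, is a filling of mass at most $C\eps$. This contradicts minimality and $\Theta(0)\ge1$.

Thus $\spt T\cap B_1$ projects onto $D_{7/8}$. If $M$ is within $h$ of this set, the base plane of $M$ makes an angle at most $C\eta$ with $\R^m$. So $M$ lies in a $C\eta$-Lipschitz graph over $\R^m$. Being open and closed in that graph within $B_1$, it contains the part over $D_{3/4}$. Apply Lemma \ref{pde}(1) with $u'=0$.
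\end{proof}

We choose orientations so that the multiplicity is $+Q$. Since the projection is onto, two planes along which $T$ is $\eps$-flat in the same ball make an angle at most $C\eps$. In particular a fast point $z$ has a plane $\pi_z$ along which $T$ is $Cr^\sigma$-flat in $B_r(z)$ for all small $r$.

\begin{Lemma}\label{cone}
Let $z\in\spt T$ and $r_j\to0$. Let $V_j$ be $(m-1)$ dimensional subspaces such that $r_j^{-m}\int_{B_{r_j}(z)}|v^\perp|^2\to0$ uniformly for unit $v\in V_j$. Then $\ba(z,r_j)/r_j\to0$.
\end{Lemma}

\begin{proof}
Let $T_j$ be the rescaled currents. Apply Lemma \ref{rot}(1) to the spans of $V_j$ and of a $2^{-l}$ net of $\spt T_j\cap B_l$. After rotating and passing to a subsequence, $V_j\to V$, and for each $R$ the sets $\spt T_j\cap B_R$ lie in one compact set. A finite rank projection that moves this set by at most $\eps$ changes $T_j$ by $C_R\eps$ in the local integral flat norm. By the Federer--Fleming theorem and the closure theorem, a subsequence converges locally in that norm to a locally integral current $T_\infty$. The proof of \cite[34.5]{Si} shows that $T_\infty$ is minimizing and that the weights converge. Hence the supports converge too.

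By the monotonicity formula $\|T_\infty\|$ is homogeneous. Then \eqref{mean} and Lemma \ref{rot}(2) show that $T_\infty$ lies in a finite dimensional subspace. The identity $\int\langle\nabla\varphi,v\rangle=\int\langle\nabla\varphi,v^\perp\rangle$ for $T_j$ shows that $\|T_\infty\|$ is invariant under $V$. A minimizing cone in $\R^N$ invariant in $m-1$ directions is a multiple of a plane \cite[\S35]{Si}.
\end{proof}

\section{Interpolation and Dirichlet minimizers}

The distance in $\QQ(\ell_2)$ is $\cG(a,a')=\min_\sigma(\sum|a_i-a'_{\sigma(i)}|^2)^{1/2}$, and $\bet$ denotes the barycenter. From \cite{BDG} we take the extension of Lipschitz maps from subsets of $\R^m$ with loss $C(m,Q)$ (Theorem 2.4.3 there). We also take the basic Sobolev theory (Section 4 there): the Poincar\'e inequality, traces, lower semicontinuity of the energy and approximation by Lipschitz maps. From \cite[Theorem 1.1 and Section 7]{BDW} we take two facts on a map $w$ that minimizes $\int|Dw|^2$ on a disc.
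\begin{itemize}
\item[(A)] It is locally H\"older continuous, with estimates depending only on $m$, $Q$ and its energy.
\item[(B)] If $w\not\equiv0$, then $k(r)=r^{1-m}\int_{\partial D_r(x_0)}|w|^2$ is positive. The frequency $r^{2-m}k(r)^{-1}\int_{D_r(x_0)}|Dw|^2$ equals $rk'/2k$ and is nondecreasing. If it is a constant $\alpha$, then $Dw_i(x)(x-x_0)=\alpha w_i(x)$ almost everywhere.
\end{itemize}
The next lemma adapts a construction of L. Kovalev \cite{Ko}.

\begin{Lemma}\label{comb}
There is a map $\Gamma:\QQ(\ell_2)^2\times[0,1]\to\QQ(\ell_2)$ such that $\Gamma(a,b,0)=a$, $\Gamma(a,b,1)=b$ and
\[
\cG(\Gamma(a,b,t),\Gamma(a',b',t'))\le C(Q)\big(\cG(a,a')+\cG(b,b')+|t-t'|\cG(a,b)\big).
\]
\end{Lemma}

\begin{proof}
For $z\in\ell_2^{2Q}$ and $t\ge0$ let $u=J_t(z)$ minimize $\frac12|u-z|^2+t\sum_{i<j}|u_i-u_j|$. This proximal map commutes with permutations. By monotonicity of the subdifferential it is $1$-Lipschitz in $z$ and $C$-Lipschitz in $t$. The minimum condition reads $u_i-z_i+t\sum_{j\ne i}c_{ij}=0$, where $c_{ij}=-c_{ji}$ is a subgradient of the norm at $u_i-u_j$. If $u_1\ne u_2$, subtract the first two conditions and multiply by $c_{12}$. Since $\langle c_{1j}-c_{2j},u_1-u_2\rangle\ge0$, we get $|u_1-u_2|+2t\le|z_1-z_2|$. Hence $u_i=u_j$ whenever $|z_i-z_j|\le2t$.

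Now let $z$ list the points of $a$ and then those of $b$. Let $a_t$ and $b_t$ be the two halves of $J_t(z)$. With $d=\cG(a,b)$ we have $a_d=b_d$. Put $\Gamma(a,b,t)=a_{2td}$ for $t\le1/2$, and $\Gamma(a,b,t)=b_{2(1-t)d}$ for $t\ge1/2$.
\end{proof}

\begin{Lemma}\label{comp}
Let $g_j:D_r\to\QQ(\ell_2)$ be Sobolev maps bounded in $L^2$ and in energy. Assume that
\[
\int_{D_a}|Dg_j|^2\le\int_{D_b}|D\Gamma(v_j,g_j,\chi)|^2+o(1)
\]
whenever $a<b<r$, the $v_j$ are uniformly bounded and uniformly Lipschitz, and the cutoff $\chi$ is $0$ on $D_a$ and $1$ outside $D_{(a+b)/2}$. Then, after unitary changes of the target, a subsequence converges in $L^2$ to a Dirichlet minimizer $g$.
\end{Lemma}

\begin{proof}
By the Poincar\'e inequality, $g_j$ is within $2^{-l}$ in $L^2$ of a map that is constant on the cells of a partition depending only on $l$. So Lemma \ref{rot}(1) makes the sequence totally bounded in $L^2$.

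Let $v=g$ outside a compact subset of $D_r$, and let $\eps>0$. Among many disjoint annuli $D_b\setminus D_a$ surrounding that set, one carries energy at most $\eps$ for $g$ and for infinitely many $g_j$. For a Lipschitz map $v'$, the hypothesis and Lemma \ref{comb} give
\[
\int_{D_a}|Dg|^2\le\int_{D_a}|Dv'|^2+C\int_{D_b\setminus D_a}\big(|Dv'|^2+|D\chi|^2\cG(v',g)^2\big)+C\eps.
\]
Let $v'$ approximate $v$, and then let $\eps\to0$.
\end{proof}

\begin{Proposition}\label{lin}
Let $w\not\equiv0$ be a Dirichlet minimizer on a disc, with $\bet\circ w=0$. Then $w$ does not vanish on any $(m-1)$ dimensional disc.
\end{Proposition}

\begin{proof}
Suppose it vanishes on such a disc, centered at $0$. Let $\alpha$ be the limit of the frequency at $0$. By (B) and Lemma \ref{comp}, the maps $w(rx)/k(r)^{1/2}$ subconverge, up to unitaries, to a minimizer $w_\infty\not\equiv0$ on $\R^m$ with constant frequency $\alpha$. By (A) the convergence is locally uniform, so $w_\infty$ vanishes on a hyperplane.

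For $v\in\ell_2$, the function $\sum_i\langle w_{\infty,i},v\rangle^2$ is homogeneous by (B). It is subharmonic by the outer variation $\varphi(x)\langle y,v\rangle v$. So its supremum on $D_1$ is at most a fixed multiple of its integral on $D_1$. By Lemma \ref{rot}(2), $w_\infty$ takes values in some $\QQ(\R^N)$. But a minimizer into $\QQ(\R^N)$ with zero barycenter either vanishes identically or has a zero set of dimension at most $m-2$ \cite[Proposition 3.22]{DS}.
\end{proof}

\section{Approximation over a minimal graph}

In this section $u$ is minimal on $D_{16}$ and $\|u\|_{C^6}\le\eps_0$. Over $D_{16}$ the current $T$ has no boundary, projects with multiplicity $Q\ge1$, and satisfies $|y-u(x)|\le h\le\eps_0$ on its support. Let $\tau$ be the distance from $\xi$ to the unit tangent $m$-vector of the graph of $u$ at $x$. Let $\bar y(x)$ be $Q^{-1}$ times the signed sum of the points $y$ in the slice of $T$ over $x$.

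\begin{Proposition}\label{approx}
There are $\eps_0,\gamma>0$ such that one can find $K\subset D_3$, a map $f:D_3\to\QQ(Y)$ with $|f|\le Ch$ and $\Lip f\le Ch^\gamma$, and a minimal $u'$ on $D_1$, with the following properties.
\begin{enumerate}
\item $\int_{D_4\times Y}\tau^2\le Ch^2$ and $\int_{D_4\times Y}\tau^3\le Ch^{2+\gamma}$.
\item Over $K$, $T$ is the graph of $u+f$. Moreover $\int|Df|^2\le Ch^2$ and $|D_3\setminus K|+\|T\|((D_3\setminus K)\times Y)\le Ch^{3/2}$.
\item If $a<b<3$, $\Lip F\le1$ and $F=f$ on $D_b\setminus D_a$, then
\[
\int_{D_a}|Df|^2\le\big(1+C\|Du\|_\infty+C(\Lip F)^2\big)\int_{D_b}|DF|^2+C_{a,b}h^{2+\gamma}.
\]
\item $\|u'-u\|_{C^6(D_1)}\le Ch$ and $\int_{D_1}|\bar y-u'|\le Ch^{1+\gamma}$.
\end{enumerate}
\end{Proposition}

\begin{proof}
\emph{Step 1: shearing.} Let $R$ be the image of $T$ under $(x,y)\mapsto(x,y-u(x))$. Let $\vec e$ orient $\R^m$, and put $\sigma=|\vec R-\vec e|$, which is comparable to $\tau$. Define
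\[
\be(A)=\tfrac12\int_{A\times Y}\sigma^2d\|R\|=\|R\|(A\times Y)-Q|A|,\qquad\mu(A)=\int_{A\times Y}\sigma\,d\|R\|.
\]
Let $D$ be a disc, and let $S$ be an integral current with bounded support in $\overline D\times Y$ and $\partial S=\partial(R\res(D\times Y))$. We claim that
\begin{equation}\label{quasi}
\be(D)\le(1+C\|Du\|_\infty)(\M(S)-Q|D|).
\end{equation}
Let $J$ be the map induced on $m$-vectors by $(a,b)\mapsto(a,b+Du(x)a)$. Then $R$ minimizes $\int|J\vec R|\,d\|R\|$. Put $\omega(\alpha)=\langle J\alpha,J\vec e\rangle/|J\vec e|$. The map $\alpha\mapsto J\alpha/|J\alpha|$ is $(1+C|Du|)$-bilipschitz on the unit sphere. So for unit $\alpha$,
\begin{equation}\label{cal}
|J\alpha|-\omega(\alpha)=(\tfrac12+O(|Du|))|\alpha-\vec e|^2.
\end{equation}
If $\alpha$ is simple, its components with two or more vertical factors are $O(|\alpha-\vec e|^2)$, and the corresponding coefficients of $\omega$ are $O(|Du|)$. We may therefore discard these coefficients without affecting \eqref{cal}. What remains of $\omega$ is
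\[
\cA(Du)\,dx+\sum_a(-1)^{a-1}\langle\partial_{q_a}\cA(Du),dy\rangle\wedge\widehat{dx_a}.
\]
This form is exact because $u$ is minimal, so it has the same integral on $S$ and on $R\res(D\times Y)$. Inequality \eqref{quasi} follows.

\emph{Step 2: the Caccioppoli inequality.} Let $r<s<16$. Push $R$ forward by $(x,y)\mapsto(x,\chi(x)y)$, where $\chi=0$ on $D_r$, $\chi=1$ near $\partial D_s$ and $|D\chi|\le2/(s-r)$. Over $D_r$ the image is $Q$ times the disc. Elsewhere the horizontal component of $\vec R$ is unchanged, and the remaining part of its image has norm at most $\sigma+Ch|D\chi|$. By \eqref{quasi},
\[
\be(D_r)\le C\be(D_s\setminus D_r)+Ch^2(s-r)^{-2}.
\]
Filling the hole and iterating gives $\be(D_8)\le Ch^2$.

\emph{Step 3: Lipschitz approximation.} Steps 3 and 4 use only \eqref{quasi} and a bound $\be(D_4)\le E$ with $E$ small. So they also apply, after scaling, in smaller discs. Put $\lambda=E^{1/(4m)}$. Let $K$ be the set of $x\in D_3$ with $\be(D_s(x))\le\lambda^2|D_s|$ for all $s\le1$. By the Vitali lemma,
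\begin{equation}\label{bad}
|D_3\setminus K|+\|R\|((D_3\setminus K)\times Y)\le CE\lambda^{-2}.
\end{equation}
For almost every $x\in K$ the slice $R_x$ has mass less than $Q+1$, hence is a point of $\QQ(Y)$. If $\varphi\in C^1(Y)$ is $1$-Lipschitz, then $\partial R=0$ implies that $x\mapsto R_x(\varphi)$ has variation measure at most $C\mu$. By the Cauchy--Schwarz inequality, the maximal function of $\mu\res D_4$ is at most $C\lambda$ on $K$. Using a countable dense family of $\varphi$ and Kantorovich duality, we see that $x\mapsto R_x$ is $C\lambda$-Lipschitz on almost all of $K$. Extend it to $f$, and truncate radially to keep the height bound.

Over $K$ the projection of $\|R\|$ is absolutely continuous. By the area formula, $R$ has no vertical part there, so it equals the graph current $\mathbf G_f$. Graph currents have no boundary over the interior of their domain; this is in \cite{DS2} for finite dimensional targets and follows in general by projection. We obtain
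\[
\int_{D_3}|Df|^2\le CE,\qquad\int_{D_3}|Df|\le C\mu(D_4)+CE/\lambda.
\]
Let $F$ be as in (3). For some $r\in(a,b)$ the slice of $R-\mathbf G_f$ by $|x|=r$ has mass at most $CE\lambda^{-2}/(b-a)$. Fill this cycle by the isoperimetric inequality, and add the part of $\mathbf G_F$ over $D_r$. Then \eqref{quasi} gives
\begin{equation}\label{compare}
\be(D_a)\le\big(\tfrac12+C\|Du\|_\infty+C(\Lip F)^2\big)\int_{D_b}|DF|^2+C_{a,b}E^{1+1/(2m-2)}.
\end{equation}

\emph{Step 4: a reverse H\"older inequality.} We claim that for every $\theta>0$, if $E$ is small enough,
\begin{equation}\label{rh}
\be(D_1)\le\theta E+C_\theta\,\mu(D_4)^2.
\end{equation}
Choose a value $c$ of $f$ with $\int\cG(f,c)\le C\int|Df|$. Divide $D_2\setminus D_1$ into $n$ annuli of equal width. On one of them $f$ has energy at most $CE/n$. Apply \eqref{compare} to $F=\Gamma(c,f,\chi)$, where $\chi$ rises from $0$ to $1$ in the inner half of that annulus. We have $\Lip F\le Cn\lambda\le1$, and
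\[
\be(D_1)\le CE/n+Cn^2\int\cG(f,c)^2+C_nE^{1+1/(2m-2)}.
\]
For the scalar function $g=\cG(f,c)$ we have $\|g\|_2^2\le\vartheta\|Dg\|_2^2+C_\vartheta\|g\|_1^2$. Choosing $n$, then $\vartheta$, then $E$, we obtain \eqref{rh}.

\emph{Step 5: higher integrability.} Now let $E=Ch^2\ge\be(D_8)$. Let $\Phi_a(t)$ be the integral of $\sigma^2\,d\|R\|$ on the part of $\{\sigma>t\}$ over $D_a$. Take $4\le a<b\le5$ with $b-a\ge1/|\log E|$, and take $E^{1/4}\le t\le E^{1/6}$.

Suppose that $x\in D_a$ satisfies $\be(D_s(x))>t^2|D_s|$ for some $s\le1$, and let $s$ be the supremum of these radii. Then $s\le(b-a)/100$ and $\be(D_s(x))\ge t^2|D_s|$, while the opposite inequality holds at the radii $4s$ and $20s$. By \eqref{rh} with a small fixed $\theta$, we get $\mu(D_{4s}(x))\ge cts^m$. The mass over this disc is at most $Cs^m$. So for a smaller $c$ the set $\{\sigma>ct\}$ contributes at least half of this lower bound.

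At almost all points over the other $x\in D_a$ we have $\sigma\le2t$, by the area formula. The Vitali lemma therefore gives, for $L\ge2$,
\[
\Phi_a(Lt)\le Ct\int_{(D_b\times Y)\cap\{\sigma>ct\}}\sigma\,d\|R\|\le C_1\big(\Phi_b(ct)-\Phi_b(Lt)\big)+\frac CL\Phi_b(Lt).
\]
Fix $L\ge2C$. Since $\Phi_a\le\Phi_b$, we find $\Phi_a(Lt)\le\frac{C_1}{C_1+1/2}\Phi_b(ct)$. Iterating this about $c'|\log E|$ times yields $\Phi_4(E^{1/6})\le CE^{1+\gamma}$ for some $\gamma>0$.

This proves (1), and \eqref{bad} proves (2). The Vitali lemma also gives $\lambda^2|D_3\setminus K|\le C\Phi_4(c\lambda)$, so that $\int_{D_3\setminus K}|Df|^2\le CE^{1+\gamma}$. Hence $\int_{D_a}|Df|^2\le2\be(D_a)+CE^{1+\gamma}$, after decreasing $\gamma$, and \eqref{compare} proves (3).

\emph{Step 6: centering.} Let $v=\bet\circ f$ and $\mathsf a=D^2\cA(Du)$. Test the stationarity of $T$ with a vertical field $\varphi(x)$. Using (2) and expanding $D\cA(Du+Df_i)$, we get
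\[
\Big|\int\mathsf a[Dv,D\varphi]\Big|\le Ch^{3/2}\|D\varphi\|_\infty,\qquad\varphi\in C_c^1(D_3;Y).
\]
Let $v_t$ be the mollification of $v$ at scale $t=h^{1/(m+6)}$. Then $\|v_t\|_{C^3}\le Ch^{1/2}$ and $\|v-v_t\|_2\le Cth$ on $D_2$. Put $U=u+v_t$. Since $\mathsf a$ is Lipschitz, for $\varphi$ vanishing on $\partial D_2$ we have
\[
\Big|\int_{D_2}D\cA(DU)\cdot D\varphi\Big|\le C\big(h^{3/2}t^{-m/2}+th+h^{3/2}\big)\|D\varphi\|_2\le Cth\|D\varphi\|_2.
\]
Let $u'$ be minimal on $D_2$ with boundary values $U$. Take $\varphi=U-u'$ and use the uniform convexity of $\cA$ near $0$. This gives $\|U-u'\|_2\le Cth$. Finally $\bar y=u+v$ on $K$, and $\int_{D_3\setminus K}|\bar y-u-v|\le Ch^{5/2}$. Together with Lemma \ref{pde}(1) this proves (4).
\end{proof}

\section{Blow up}

Given $T$, the plane $\R^m$ and a number $h>0$, define a Hilbert seminorm on square integrable fields $X:B_1\to\ell_2$ by
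\begin{equation}\label{semi}
[X]^2=\int_{B_1}|X|^2+h^{-2}\inf_{\lambda,b}\int_{B_1}|X-\lambda y-b(x)|^2.
\end{equation}
Here $\lambda\in\R$, and $b:\R^m\to\ell_2$ is any bounded Borel map.

\begin{Proposition}\label{blow}
Let $T_j$ be $\eps_j$-flat in $B_{32}(0)$ along $\R^m$, with $\eps_j\to0$. Let $0<h_j\to0$ satisfy $\bh_j(0,32)\le h_j$. For a subsequence there is a Dirichlet minimizer $w$ on $D_1$, with $\bet\circ w=0$, such that the following hold whenever $\spt T_j\ni z_j\to(x_0,0)$ and $\overline D_{2s}(x_0)\subset D_1$.
\begin{enumerate}
\item $\limsup h_j^{-2}\bh_j(z_j,s)^2\le Cs^{-m}\int_{D_{2s}(x_0)}|w|^2$.
\item For all $1$-Lipschitz graphs $\mathscr S_j$ over $\R^m$,
\[
\liminf h_j^{-2}\int_{B_s(z_j)}\dist(\cdot,\mathscr S_j)^2\ge c\int_{D_{s/2}(x_0)}|w|^2.
\]
Also $\liminf h_j^{-2}\bh_j(z_j,s)^2\ge cs^{-m}\int_{D_{s/4}(x_0)}|w|^2$.
\item Suppose that $w\not\equiv0$ and $w(0)=0$. Then there is $c'>0$ such that, for large $j$, every $(m-1)$ dimensional subspace contains a unit vector $v$ with $[v^\perp]_j\ge c'$.
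\end{enumerate}
\end{Proposition}

\begin{proof}
Lemma \ref{flat} and Proposition \ref{approx} provide $u_j,K_j,f_j,u_j'$, with $Du_j\to0$. By Proposition \ref{approx}(3), the maps $g_j=f_j/h_j$ satisfy the hypothesis of Lemma \ref{comp}. Let $g$ be their limit and put $w=g-\bet\circ g$. The energy of $g$ is that of $w$ plus $Q$ times that of $\bet\circ g$, so $w$ is minimizing.

By Proposition \ref{approx}(2) and (4), $h_j^{-2}\int_{A\times Y}|y-u_j'|^2\to\int_A|w|^2$ for discs $A\subset D_1$. So Lemma \ref{pde}(3) gives (1). The distance to $\mathscr S_j$ is at least half the vertical distance, and $\sum|y_i-c|^2$ is least when $c$ is the barycenter. This gives the first part of (2), and the second part follows by Lemma \ref{flat}.

If (3) fails, there are subspaces of dimension $m-1$ on whose unit spheres $[v^\perp]_j\to0$. Take $v_j=(a_j,c_j)$ in such a sphere, with $a_j\to a$. The first term of \eqref{semi} forces $c_j\to0$. On the sheet of slope $Du_j+Df_{j,i}$ over $K_j$,
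\[
v_j^\perp=(\text{a function of }x)-(0,Df_{j,i}\,a_j)+o(1)|Df_j|.
\]
Put $w_j=g_j-\bet\circ g_j$. The second term of \eqref{semi} yields numbers $\lambda_j$ with
\[
\int_{K_j\cap D_{1/2}}\sum_i|Dw_{j,i}\,a_j-\lambda_jw_{j,i}|^2\to0.
\]
By Proposition \ref{lin}, $w\not\equiv0$ on $D_{1/2}$, so the $\lambda_j$ are bounded. In the limit $\partial_a|w|^2=2\lambda|w|^2$ on $D_{1/2}$. This holds for $m-1$ orthonormal vectors $a$. Since $w$ is continuous and $w(0)=0$, it vanishes on an $(m-1)$ dimensional disc. This contradicts Proposition \ref{lin}.
\end{proof}

\begin{Corollary}\label{uc}
For every $K$ there are $\eps,c>0$ with the following property. Let $T$ be $\eps$-flat in $B_{320r}(z)$ along $\R^m$, and let $\bh(z,320r)\le K\bh(z,r)$. Then
\[
\int_{B_r(z')}\dist(\cdot,\mathscr S)^2\ge cr^m\bh(z,r)^2
\]
for every $z'\in\spt T\cap B_{5r}(z)$ and every $1$-Lipschitz graph $\mathscr S$ over $\R^m$.
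\end{Corollary}

\begin{proof}
Otherwise blow up a sequence of counterexamples with $r=1/10$ and $h_j=\bh_j(0,32)$. By (1), $w\not\equiv0$. By (2), $w$ vanishes on a disc. This contradicts Proposition \ref{lin}.
\end{proof}

\begin{Definition}\label{contr}
A set $A\subset\Sing T$ is \emph{controlled} if there are $C,r_0>0$ and numbers $\Pi(z,r)\ge0$, for $z\in A$ and dyadic $r\le r_0$, with the following properties. First, $\sum_r\Pi(z,r)<\infty$ for each $z$. Second, for each $(z,r)$ there is an $(m-2)$ dimensional subspace $V$ such that
\[
\dist(z'-z,V)^2\le Cr^2\big(\Pi(z,r)+\Pi(z',r)\big)\qquad\text{for all }z'\in A\cap B_r(z).
\]
\end{Definition}

To verify the second property we rescale $B_r(z)$ to $B_1$ and choose a horizontal plane and a number $h$. It is then enough to check two conditions.
\begin{itemize}
\item[(C1)] Every $(m-1)$ dimensional subspace contains a unit $v$ with $[v^\perp]^2\ge1/C$.
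\item[(C2)] $[(\zeta-z')^\perp]^2\le C\Pi(z',r)$ for all $z'\in A\cap B_r(z)$.
\end{itemize}
Indeed, by (C1) the spectral subspace of the form $v\mapsto[v^\perp]^2$ for the interval $[0,1/C)$ lies in some $V$ of dimension $m-2$. Thus $\dist(v,V)^2\le C[v^\perp]^2$. Now use $(z'-z)^\perp=(\zeta-z)^\perp-(\zeta-z')^\perp$.

\section{Frequency function}

Let $s_0\le1$, and let $M$ be the graph of a map $u$ on $D_{2s_0}$, not necessarily minimal, with $\|u\|_{C^6}\le\kappa\le\eps_0$. Assume that over this disc $T$ has no boundary and $|y-u(x)|\le s_0/10$. Let $\bp$ be the nearest point projection on $M$, and $\nu=\zeta-\bp(\zeta)$. Objects defined on $M$ are evaluated at $\bp(\zeta)$.

Let $P$ be the projection on the tangent plane of $M$, $\xi_M$ its orientation, and $\vec H$ the mean curvature. Put $\tau=|\xi-\xi_M|$ and $L=P^\perp P_TP$. Let $\rho$ be the geodesic distance from $(0,u(0))$, and put $V=\rho\nabla\rho$ and $\psi=(s^2-\rho^2)_+$. For $s\le s_0$ define
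\[
\mathsf H=\int|\nu|^2\psi^2,\quad\mathsf D=\int|L|^2\psi^3,\quad\mathsf I=\int\langle LV,\nu\rangle\psi^2,\quad\mathsf G=\int|LV|^2\psi^2,
\]
\[
\mathsf N=\frac{\mathsf D}{\mathsf H},\qquad\mathsf P=\frac{\mathsf G\mathsf H-\mathsf I^2}{\mathsf H^2}=\frac1{\mathsf H}\int\Big|LV-\frac{\mathsf I}{\mathsf H}\nu\Big|^2\psi^2.
\]
The errors are measured by
\[
\mathfrak e=\tau^3+|\nu|^3+|\nu|(|\vec H|+|\nabla\vec H|),\qquad\omega(s)=\kappa s+\frac{s^4}{\mathsf H(s)}\int_{\rho<s}\mathfrak e.
\]

\begin{Proposition}\label{freq}
Wherever $\mathsf H>0$ and $\omega\le1$,
\[
s\mathsf H'/\mathsf H=m+4+\mathsf N/3+O(\omega),\qquad s\mathsf N'=12\mathsf P+O(\omega(\mathsf N+1)).
\]
\end{Proposition}

\begin{proof}
Let $A$ be the second fundamental form of $M$, and define $S$ by $\langle Se,e'\rangle=\langle A(e,e'),\nu\rangle$. Then $\tr S=\langle\vec H,\nu\rangle$ and
\[
D\bp=(I-S)^{-1}P,\quad PP_TP=P-L^*L+O(\tau^3),\quad\langle\xi,\xi_M\rangle=1-\tfrac12|L|^2+O(\tau^3).
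\]
All traces below involve operators of rank at most $m$. Let $\varphi$ be a function on $M$ and $Z$ a tangent field. Put $B=\nabla Z$ and $|Z|_1=|Z|+|B|$. The formulas above give
\begin{align}
\Div_T(\varphi\nu)&=\varphi|L|^2+\langle L\nabla\varphi,\nu\rangle+O\big(\kappa|\varphi||\nu|^2+(|\varphi|+|\nabla\varphi|)\mathfrak e\big),\label{v1}\\
\Div_T(|\nu|^2Z)&=|\nu|^2\tr B+2\langle LZ,\nu\rangle+O(|Z|_1\mathfrak e).\label{v2}
\end{align}
Write $O^*$ for $O(\kappa|\nu|^2|Z|_1+\kappa|\nu||L||Z|+|Z|_1\mathfrak e)$. In the same way,
\begin{align*}
\Div_TZ&=\tr B-\tr(L^*LB)+\tr(SB)+\langle L,A(\cdot,Z)\rangle+O^*,\\
\Div_T(SZ)&=\tr(SB)+\langle L,A(\cdot,Z)\rangle+O^*.
\end{align*}
In the last line we differentiated $SZ=\sum\langle A(e_a,Z),\nu\rangle e_a$. By the Codazzi equation, the derivative of $A$ contributes $\langle\nabla_Z\vec H,\nu\rangle$ to the linear terms, and this is part of $O^*$.

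If $Z$ has compact support, the form $\bp^*((\tr B)\,\mathrm{vol}_M)$ is exact and so has integral zero on $T$. Its value on $\xi$ is
\[
\tr B\,\langle\xi,\xi_M\rangle/\det(I-S)=(1-\tfrac12|L|^2)\tr B+O^*.
\]
Subtracting this from $\Div_T(Z-SZ)$, we obtain
\begin{equation}\label{v3}
\int\big(\tfrac12|L|^2\tr B-\tr(L^*LB)\big)=\int O^*.
\end{equation}
We have $|V|=\rho$ and $\nabla V=I+O(\kappa\rho)$. Take $\varphi=\psi^3$ in \eqref{v1}, $Z=\psi^2V$ in \eqref{v2}, and $Z=\psi^3V$ in \eqref{v3}. The results are
\begin{align*}
\mathsf D&=6\mathsf I+O(\omega\mathsf H),\\
s\mathsf H'&=(m+4)\mathsf H+2\mathsf I+O(\omega\mathsf H),\\
s\mathsf D'&=(m+4)\mathsf D+12\mathsf G+O(\omega(\mathsf D+\mathsf H)).
\end{align*}
The proposition follows by substitution.
\end{proof}

\section{Finite order of vanishing}\label{s:order}

\begin{Proposition}\label{order}
If $z_0$ is fast and $\bh(z_0,r)=O(r^n)$ for every $n$, then $z_0$ is regular.
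\end{Proposition}

\begin{proof}
Put $b=m+7$ and fix $k$ with $\gamma(k-1)\ge b+2$, where $\gamma\le1$. Then fix $\eps$ and $c_0$ small. After a translation and a dilation, $z_0=0$, the current is $\eps$-flat in $B_1$ along $\R^m$, and $\bh(0,s)\le\eps_1s^k$ for $s\le1$, with $\eps_1$ as small as we wish. Let $\Sigma=\spt T\cap B_1$. For $z\in\Sigma\cap B_{1/4}$ put
\[
\varrho(z)=\sup\{s\le1/2:\bh(z,s)\ge\eps s^k\},\qquad\sup\emptyset=0.
\]
Since $\bh(z,s)\le\bh(0,|z|+s)$, we have $\varrho(z)\le c_0|z|$, and $\varrho(z)=O(|z|^n)$ for every $n$. By monotonicity, $\bh(z,\varrho(z))=\eps\varrho(z)^k$ when $\varrho(z)>0$.

\smallskip\noindent\emph{Claim.} Let $0<s\le1/2$ and $s\ge\varrho(z)$. Then $T$ is $C\eps$-flat in $B_s(z)$ along $\R^m$. There is a minimal $u_{z,s}$ on $D_{s/4}(pz)$, with $|D^lu_{z,s}|\le C\eps$ for $1\le l\le6$, such that $|y-u_{z,s}|\le C\eps s^k$ on all of $\Sigma$ over this disc.

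\smallskip
We descend from a scale in $[1/16,1/2]$ by factors of $8$. If the claim holds at $s$, then $T$ is $C\eps$-flat in $B_{s/8}(z)$, and this ball contains all of $\Sigma$ over $D_{s/16}(pz)$. Lemma \ref{flat} gives the next graph. By Lemma \ref{pde}(1), the $l$-th derivatives of the two graphs differ by at most $C\eps s^{k-l}$. These errors are summable, so the constants do not deteriorate. The claim is proved.

If $\varrho$ vanishes near $0$, the claim shows that $\Sigma$ is a $C^{1,1}$ graph there. Then $0$ is regular, by the constancy theorem and Schauder theory. So we assume that $\Delta_0(s)=\sup_{\Sigma\cap B_{s/2}}\varrho$ is positive for all $s>0$, and we seek a contradiction. Take a small $s_1>0$ and $0<\delta_0<\Delta_0(s_1)$. No constant below depends on $s_1$ or $\delta_0$.

\emph{Gluing.} The function
\[
\delta(x)=\max\Big\{\delta_0,\ \sup_z\big(\varrho(z)-|x-pz|\big)\Big\}
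\]
is positive and $1$-Lipschitz. Take a Whitney cover of $D_{1/8}$ by discs $D_{\delta_i/10}(x_i)$, where $\delta_i=\delta(x_i)$. Take a partition of unity $\chi_i$ supported in the doubled discs, which have bounded overlap, with $|D^l\chi_i|\le C\delta_i^{-l}$. Apply Proposition \ref{approx} at scale $\delta_i$ to $u_{z,64\delta_i}$, where $z\in\Sigma$ lies over $x_i$. The scaled height is at most $C\eps\delta_i^{k-1}$. We obtain minimal maps $u_i$ on $D_{\delta_i}(x_i)$ such that the mean of $|\bar y-u_i|$ is at most $C\eps\delta_i^{k+b}$.

The function $\bar y$ does not depend on $i$. By Lemma \ref{pde}(1), the map $u=\sum\chi_iu_i$ therefore satisfies $|D^l(u-u_i)|\le C\eps\delta_i^{k+b-l}$ on $\spt\chi_i$, for $l\le6$. In particular $\|u\|_{C^6}\le C\eps$ on $D_{1/16}$. For the graph $M$ of $u$ we have, over $\spt\chi_i$,
\[
|\nu|\le C\eps\delta_i^k,\qquad|\vec H|+|\nabla\vec H|\le C\delta_i^{k+b-3},\qquad\int\tau^3\le C\delta_i^{m+2k+b}.
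\]
Let $\Delta=\Delta(s)$ be the supremum of $\delta$ on the projection of the geodesic ball $\{\rho<s\}\subset M$. For $s_1\le s\le1/32$ we have
\[
\delta_0<\Delta_0(s)\le\Delta(s)\le\sup_{\Sigma\cap B_{4s}}\varrho\le4c_0s.
\]
Summing over $i$ gives
\begin{equation}\label{up}
\int_{\rho<s}\mathfrak e\le C\Delta^{2k+m+4},\qquad\mathsf H(s)\le C\Delta^{2k}.
\end{equation}

\emph{Lower bound.} Since $\Delta>\delta_0$, there are a point $(x,u(x))$ in the geodesic ball and a point $z\in\Sigma$ such that $\varrho=\varrho(z)$ satisfies $\varrho-|x-pz|>\Delta/2$. Here $\varrho\le4c_0s$. Move from $(x,u(x))$ toward the center by at most $3\varrho$ to reach a point with $\rho\le s-3\varrho$. Let $z'\in\Sigma$ have the same projection as this point. Then $|z'-z|<5\varrho$, and $\psi\ge s\varrho$ on $\Sigma\cap B_\varrho(z')$. Moreover $\bh(z,320\varrho)\le320^k\bh(z,\varrho)$. Corollary \ref{uc} applies if $\eps$ is small, and yields
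\begin{equation}\label{low}
\mathsf H(s)\ge cs^2\varrho^{2k+m+2}\ge cs^2\Delta^{2k+m+2}.
\end{equation}

\emph{Conclusion.} By \eqref{up} and \eqref{low}, $\omega(s)\le Cs$. Fix $s_0$ so small that $\omega\le1$ on $[s_1,s_0]$. Since $\Delta(s_0)\ge\Delta_0(s_0)$, \eqref{low} bounds $\mathsf H(s_0)$ from below and $\mathsf N(s_0)$ from above, independently of $s_1$. Proposition \ref{freq} gives $\mathsf N'\ge-C(\mathsf N+1)$. So $\mathsf N\le C$ on $[s_1,s_0]$, and therefore $\mathsf H(s_1)\ge cs_1^C$. But \eqref{up} gives $\mathsf H(s_1)=O(s_1^n)$ for every $n$. This is absurd for small $s_1$.
\end{proof}

\section{Fast points}

\begin{Proposition}\label{fast}
The fast singular points form a countable union of controlled sets.
\end{Proposition}

\begin{proof}
Let $0$ be such a point, with plane $\R^m$ and exponent $\sigma$. Constants may depend on the point. By Proposition \ref{order}, $\bh(0,r)>0$ for all $r$. Let $r_j=2^{-j}$, and rescale $B_{r_j}$ to $B_1$. For large $j$, Lemma \ref{flat} and Proposition \ref{approx}(4), applied at scale $2$, give a minimal graph $M_j$ of a map $u_j$ on $D_2$. Its $C^6$ norm is at most $\kappa_j=Cr_j^\sigma$, and it lies within $Ch_j$ of $T$, where $h_j=\bh(0,64r_j)/r_j\le C\kappa_j$.

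Form the quantities of Proposition \ref{freq} for $M_j$. Put
\[
a_j=r_j\mathsf H_j(1)^{1/2},\qquad e_j=\log(a_j/a_{j+1}),\qquad\mathsf P_j=\min_{[3/8,5/8]}\mathsf P.
\]
By Lemma \ref{pde}(3),
\begin{equation}\label{ah}
c\,\bh(0,r_j/4)\le a_j\le C\bh(0,64r_j).
\end{equation}

\smallskip\noindent\emph{Claim.} If $a_{j-8}\le Ka_j$ and $j$ is large in terms of $K$, then
\begin{equation}\label{convex}
e_{j+1}\le e_j-c\mathsf P_j+C_Kr_j^{\sigma\gamma}.
\end{equation}

\smallskip
By \eqref{ah}, $h_j^2\le C_K\mathsf H_j(1)$. By Proposition \ref{approx}(1), $\mathsf D_j\le Ch_j^2$ and $\int\mathfrak e\le Ch_j^{2+\gamma}$. So $\mathsf N_j(1)\le C_K$. A continuity argument with Proposition \ref{freq} gives, on $[1/4,1]$,
\[
\mathsf H_j\ge c_Kh_j^2,\qquad\mathsf N_j\le C_K,\qquad\omega\le C_Kr_j^{\sigma\gamma}.
\]
Next, $\mathsf H_j(s)=\int|y-u_j|^2(s^2-|x|^2)_+^2+O(\kappa_jh_j^2)$. The maps $u_j,u_{j+1},u_{j+2}$ all approximate $\bar y$. So in the $j$-th picture they differ by $O(h_j^{1+\gamma})$ on the discs that matter. Consequently, up to errors $C_Kr_j^{\sigma\gamma}$,
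\[
6e_j=\int_{1/2}^1\mathsf N_j\frac{ds}s,\qquad6e_{j+1}=\int_{1/4}^{1/2}\mathsf N_j\frac{ds}s.
\]
The formula for $\mathsf N'$ now proves the claim.

By Proposition \ref{order} there is $K_0$ such that $\bh(0,2^{14}r_j)\le K_0\bh(0,r_j/8)$ for infinitely many $j$. For such a $j$, \eqref{ah} bounds $e_{j-8},\dots,e_j$ by some $K_1$. Take $K=\exp(8K_1+8)$ and take this $j$ large. By induction, \eqref{convex} holds at all later indices and $e_i\le K_1+1$ there.

Since $\mathsf N\ge0$, the $e_j$ are bounded below. Hence $\sum\mathsf P_j<\infty$ and $e_j$ converges. Its limit is at least $\log2$, because $a_j\le Cr_j$. By \eqref{ah}, for small $r$ and all $\theta\le1$,
\begin{equation}\label{dbl}
\bh(0,2r)\le C\bh(0,r),\qquad\bh(0,\theta r)\le C\theta^{1/2}\bh(0,r).
\end{equation}

In \eqref{semi} we use, at a fast point $z$, the plane $\pi_z$ and $h=\bh(z,32r)/r$. By \eqref{dbl} and Proposition \ref{blow}(1) and (2), every blow up at $z$ has $w\not\equiv0$ and $w(0)=0$. So Proposition \ref{blow}(3) gives (C1) for small $r$, with a constant depending on $z$.

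Split the fast singular points into countably many sets $A$ on which $\sigma$, all the constants above and all the threshold radii are uniform. It remains to check (C2). Let $z,z'\in A$ with $|z-z'|<r$. Use the graph $M_j$ of $z'$ with $r_j=8r$, and rescale so that $z'=0$ and $r_j=1$. The planes $\pi_z$ and $\pi_{z'}$ make an angle $O(\kappa_j)$. So $M_j$ is also the graph over $\pi_z$ of a map $u$ with $C^2$ norm $O(\kappa_j)$. Use the coordinates $(x,y)$ of $\pi_z$.

On $\spt T\cap B_{1/4}$ we have $P_T=P+L+L^*+O(\tau^2)$, and $P^\perp\zeta$ and $V-\zeta$ are $O(\kappa_j)$. Thus
\[
\zeta^\perp=P^\perp\zeta-LV+O(\kappa_j\tau+\tau^2).
\]
Both $P^\perp\zeta$ and $\nu$ equal $y$ plus a function of $x$, up to $O(\kappa_j|\nu|)$. Choose $s$ with $\mathsf P(s)=\mathsf P_j$. Then $\psi\ge c$ on $\spt T\cap B_{1/4}$ and $|\mathsf I/\mathsf H|\le C$. So
\[
\inf_{\lambda,b}\int_{B_{1/4}}|\zeta^\perp-\lambda y-b(x)|^2\le Ch_j^2(\mathsf P_j+r_j^{\sigma\gamma}),\qquad\int_{B_{1/4}}|\zeta^\perp|^2\le C\kappa_j^2.
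\]
The ball $B_{1/4}$ contains the image of $B_r(z)$, and $h_j\le Ch$ by \eqref{dbl} at $z$. So (C2) holds with $\Pi(z',r)=\mathsf P_j+r_j^{\sigma\gamma}$.
\end{proof}

\section{Slow points}

Let $0$ be a slow point. Constants may depend on it. A dot denotes $r\,d/dr$, and now $\psi=(1-|\zeta|^2/r^2)_+$. Define
\[
W(r)=r^{-m}\int\psi^3-\Theta(0)\int_{\R^m}(1-|x|^2)_+^3dx,\qquad G(r)=r^{-m-2}\int\psi^2|\zeta^\perp|^2,
\]
\[
H(r)=\min_\pi r^{-m-2}\int\psi^2\dist(\zeta,\pi)^2.
\]
The minimum is over $m$-planes through $0$, and is attained by the spectral theorem. The function $H$ is positive and locally Lipschitz. For an optimal plane, let $y$ be the component of $\zeta$ normal to it, and put
\[
I=-r^{-m-2}\int\psi^2\langle y,\zeta^\perp\rangle,\qquad\lambda=\frac IH,\qquad\mathcal P=\frac GH-\lambda^2=\frac{r^{-m-2}}H\int\psi^2|\zeta^\perp+\lambda y|^2.
\]

\begin{Theorem}\label{slow}
At a slow point $\dot H/H\to0$ as $r\to0$, outside a null set of radii. Moreover there is a bounded nondecreasing function $\Phi$ such that $\mathcal P+G\le\dot\Phi$ for almost every small $r$.
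\end{Theorem}

\begin{proof}
\emph{Step 1: three identities.} Put $E(r)=H(64r)$. By Lemma \ref{pde}(3), the optimal planes at $r$ and at $64r$ make an angle at most $CE^{1/2}$, and $|y|^2\le Cr^2E$ on $\spt T\cap B_{32r}$. Stationarity with the field $\psi^3\zeta$ gives
\[
\dot W=6G.
\]
Hence $W\ge0$, and both $W$ and $G$ tend to $0$ with $r$. Where $H$ is differentiable, its derivative can be computed with the optimal plane held fixed. Stationarity with $\psi^2|y|^2\zeta$ then gives
\begin{equation}\label{Hdot}
\dot H=2I+4r^{-m-4}\int\psi|y|^2|\zeta^\perp|^2=(2\lambda+e)H,\qquad0\le e\le C\frac EH\,G(2r).
\end{equation}
The third identity is approximate: for small $r$, and with a new $\gamma>0$,
\begin{equation}\label{WI}
|W-3I|\le CE^{1+\gamma}.
\end{equation}
We need only consider small $E$. Scale so that $r=1$, and apply Proposition \ref{approx}(1) with $u=0$. Let $\psi_0=(1-|x|^2)_+$. Then
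\[
\psi^3=\psi_0^3-3\psi_0^2|y|^2+O(|y|^4),\qquad Q\int\psi_0^3dx=\int\psi_0^3\langle\xi,\vec e\rangle.
\]
Also $1-\langle\xi,\vec e\rangle=\frac12|\nabla^Ty|^2+O(\tau^3)$. Therefore
\[
\int\psi^3-Q\int\psi_0^3dx=\tfrac12\int\psi^3|\nabla^Ty|^2-3H+O(E^{1+\gamma}).
\]
Stationarity with $\psi^3y$ gives $\int\psi^3|\nabla^Ty|^2=6H+6I$. So the right side is $3I+O(E^{1+\gamma})$. Both $W$ and $I$ tend to $0$ with $r$. Hence for small $r$ and small $E$ the integer $Q$ must equal $\Theta(0)$, and \eqref{WI} follows.

\emph{Step 2: the truncated frequency.} Put $n=W/(3H)$ and $\beta=\gamma/(1+\gamma)$. Consider an interval of small radii on which
\begin{equation}\label{boot}
E\le200H,\qquad n\le1.
\end{equation}
There \eqref{WI} gives $|\lambda-n|\le C_1H^\gamma$, and \eqref{Hdot} gives $e\le CG(2r)$. Moreover
\[
\dot n=2G/H-n(2\lambda+e)=2\mathcal P+2\lambda(\lambda-n)-ne.
\]
Let $F=(n-2C_1H^\gamma)_+$. We distinguish two cases.

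\noindent\emph{Case 1: $F=0$.} Here $\dot F=0$ almost everywhere, and $W\le CH^{1+\gamma}$. Hence
\[
\mathcal P\le G/H\le CW^{\beta-1}\dot W.
\]
(If $W=0$ then $G=\mathcal P=0$.)

\noindent\emph{Case 2: $F>0$.} Here $n/2\le\lambda\le2n$ and $H^\gamma\le CW^\beta$. Differentiating $F$ gives
\[
\dot F\ge2\mathcal P-CH^\gamma\lambda-CG(2r).
\]
Since $n\le2\lambda$ and $\lambda^2\le G/H$, we have $\lambda\le2\lambda^2/n\le6G/W=\dot W/W$. Thus $H^\gamma\lambda\le CW^{\beta-1}\dot W$.

In both cases, for a suitable $C_2$, the function
\[
\Phi(r)=F(r)+C_2W(r)^\beta+C_2W(2r)
\]
satisfies $\dot\Phi\ge\mathcal P+G$ on the interval.

We record two more bounds, in which $o(1)$ refers to $r\to0$. If $n\ge4C_1H^\gamma$ then $n\le2F$, and otherwise $n\le CW^\beta$. Also $|\lambda|\le n+\min\{C_1H^\gamma,(G/H)^{1/2}\}$. So, on the interval,
\begin{equation}\label{small}
n\le2F+o(1),\qquad|\dot H|/H\le2n+o(1).
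\end{equation}

\emph{Step 3: the interval reaches $0$.} Let $0<\sigma\le1/3$. Since $0$ is slow, Lemma \ref{pde}(3) shows that $H(r)r^{-\sigma}$ is unbounded near $0$. Maximize it on $[t,r_0]$, with $r_0$ fixed and $t\to0$, and move slightly to the right of the maximum point. We find arbitrarily small $R$ with
\[
\dot H(R)\le\sigma H(R),\qquad H(s)\le2(s/R)^\sigma H(R)\quad\text{for }R\le s\le r_0.
\]
Then $E(R)\le8H(R)$ and $\lambda(R)\le\sigma/2$, so $F(R)\le\sigma/2$. Thus \eqref{boot} holds strictly at $R$.

Suppose that \eqref{boot} holds on $[r,R]$. There $F\le\Phi(R)\le\sigma/2+o(1)$, where now $o(1)$ refers to $R\to0$. By \eqref{small}, $n\le2\sigma$ and $|\dot H|\le3\sigma H$ on $[r,R]$, if $R$ is small. Hence $E(r)\le2\cdot64^{3\sigma}H(r)\le128H(r)$. So \eqref{boot} holds strictly at $r$, and by continuity it holds on $(0,R]$. As $\sigma$ is arbitrary, the theorem follows.
\end{proof}

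\begin{Proposition}\label{slowc}
The slow points form a countable union of controlled sets.
\end{Proposition}

\begin{proof}
In \eqref{semi} we use an optimal plane at $(z,r)$ and $h=H(z,r)^{1/2}$. Suppose that (C1) fails at $z$ along radii $r_j\to0$, with constants tending to infinity. By Lemma \ref{cone}, $h_j=H(z,r_j)^{1/2}\to0$. By Theorem \ref{slow}, $H(z,\theta r_j)/h_j^2\to1$ for every $\theta>0$. So Proposition \ref{blow} applies to the rescaled currents, with heights $Ch_j$.

Since $\bh_j(0,\theta)\le\ba_j(0,\theta)\le C\theta h_j$ for large $j$, part (2) gives $w(0)=0$. Suppose that $w\equiv0$. By part (1) and Lemma \ref{flat}, $T_j$ is within $o(h_j)$ of a minimal graph over $D_{1/8}$. That graph is within $Ch_j$ of a plane, so its curvature near $0$ is at most $Ch_j$. Then $H(z,\theta r_j)\le(C\theta^2+o(1))h_j^2$, which is false for small $\theta$. Thus $w\not\equiv0$, and part (3) gives a contradiction. So (C1) holds for small $r$.

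Split the slow points into countably many sets $A$ on which the constants and threshold radii are uniform. Put $\Pi(z,r)=\Phi_z(8r)-\Phi_z(4r)$. Let $z,z'\in A$ with $|z-z'|<r$, and scale so that $z=0$ and $r=1$. Choose $s\in[4,8]$ such that the quantities at $(z',s)$, which we mark with primes, satisfy $\mathcal P'+G'\le C\Pi(z',r)$. Then
\[
\int_{B_1}|(\zeta-z')^\perp|^2\le CG',\qquad\int_{B_1}|(\zeta-z')^\perp+\lambda'y'|^2\le CH'\mathcal P'.
\]
By \eqref{boot} at both points and Lemma \ref{pde}(3), $H'$ is comparable to $h^2$, and the two optimal planes make an angle at most $Ch$. Hence $y'$ equals $y$ plus an affine function of $x$, up to an error at most $Ch|y|$. After multiplication by $\lambda'$, this error has square integral at most $C\lambda'^2h^4\le Ch^2G'$. Therefore $[(\zeta-z')^\perp]^2\le C(\mathcal P'+G')$, which is (C2).
\end{proof}

\section{Proof of Theorem \ref{main}}

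Put $d=m-2$. For a finite Borel measure $\mu$ on $\ell_2$ let
\[
\beta_\mu(z,t)^2=\inf_{\mathscr L}\ t^{-d-2}\int_{B_t(z)}\dist(\cdot,\mathscr L)^2d\mu,
\]
where $\mathscr L$ ranges over affine $d$-planes. We use the following results of N. Edelen, A. Naber and D. Valtorta \cite[Section 2]{ENV}, which hold in Hilbert space for $d\ge1$.
\begin{itemize}
\item[(R1)] Let $X\subset B_r(z)$ be finite and $\rho$-separated, with $\rho\le r$, and let $\mu=\rho^d\sum_{x\in X}\delta_x$. If $\int_0^{2r}\beta_\mu(x,t)^2dt/t\le M$ for all $x\in X$, then $\mu(\ell_2)\le c(d)(1+M)r^d$.
\item[(R2)] If at $\mu$ almost every $z$ the upper $d$-density of $\mu$ is positive and finite and $\int_0^1\beta_\mu(z,t)^2dt/t<\infty$, then $\mu$ is carried by a $d$ rectifiable set.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{fast} and \ref{slowc} it suffices to treat one controlled set $A$. Let $\delta>0$ be small in terms of its constant $C$. Subdividing $A$ and decreasing $r_0$, we may assume that $\sum_{t\le r_0}\Pi(z,t)\le\delta$ on $A$. We may also assume that $A$ has diameter less than $r_0/100$ and that $\overline A$ is a compact subset of $\Sing T$.

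Let $\mu$ be a finitely supported measure on $A$, and let $t\le r_0$ be dyadic. Suppose that $\mu(B_t(z))\le C_0t^d$ for all $z\in\spt\mu$. Definition \ref{contr} and Fubini's theorem give
\begin{equation}\label{beta}
\int_{B_r(z_0)}\beta_\mu(z,t)^2d\mu(z)\le CC_0\int_{B_{r+t}(z_0)}\Pi(z,t)\,d\mu(z).
\end{equation}

Let $X\subset A$ be finite and $\rho$-separated, with $\rho<r_0/100$, and let $\mu=\rho^d\sum_{x\in X}\delta_x$. Let $C_0$ be the supremum of $r^{-d}\mu(B_r(z))$ over $z\in X$ and $r\ge\rho$. Choose such a ball $B_r(z_0)$ with $r\le r_0/50$ and $\mu(B_r(z_0))\ge C_0r^d/2$. At points of $X$, $\beta_\mu$ vanishes for $t\le\rho$. Summing \eqref{beta} over dyadic $t\in[\rho,4r]$ we find
\[
\int_{B_r(z_0)}\int_0^{2r}\beta_\mu(z,t)^2\frac{dt}t\,d\mu(z)\le CC_0^2\delta r^d.
\]
So the inner integral is at most $CC_0\delta$ for at least half of the points of $X\cap B_r(z_0)$. Applying (R1) to these points gives $C_0\le4c(d)(1+CC_0\delta)$. Hence $C_0\le8c(d)$ if $\delta$ is small. This proves conclusion (2) for $K=\overline A$. It also shows that $\mu_K=\cH^d\res K$ satisfies $\mu_K(B_t(z))\le Ct^d$ for all balls.

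Push $\mu_K$ forward by Borel maps $K\to A$ that take finitely many values and tend uniformly to the identity. Apply \eqref{beta} to the resulting measures, at finitely many scales, and pass to the limit. We obtain
\[
\int\int_0^{r_0/4}\beta_{\mu_K}(z,t)^2\frac{dt}t\,d\mu_K(z)\le C\delta\mu_K(K).
\]
The upper density of $\mu_K$ is at least $2^{-d}$ almost everywhere. So (R2) proves conclusion (1), and the theorem holds for $m\ge3$.

Finally let $m=2$. The product of $T$ with the interval $[0,1]$ is mass minimizing in $\ell_2\times\R$, by slicing. Its singular set contains $\Sing T\times(0,1)$, and has $\sigma$-finite $\cH^1$ measure by the case $m=3$. Therefore $\Sing T$ is countable.
\end{proof}

\end{document}
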